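\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sL}{\mathsf L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{RHproblem}[theorem]{RH problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The ``good'' Boussinesq equation]{The ``good'' Boussinesq equation: \\ global existence, blow-up, and inverse scattering}
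\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Schwartz class initial data give rise to global solutions of the ``good'' Boussinesq system $u_t=v_x$, $v_t+\frac13u_{xxx}+\frac43(u^2)_x=0$ on the line. The solution is global if and only if the data are solitonless, and this happens if and only if the third-order Lax operator is disconjugate. Every other solution blows up in finite time, both forward and backward. For solitonless data, we show that the solution is given for all times by a uniquely solvable row-vector Riemann-Hilbert problem. No smallness or genericity assumption is made.
\end{abstract}

\maketitle

\noindent
{\small{\sc AMS Subject Classification (2020)}: 35G25, 35Q15, 37K15, 35B44, 34C10.}

\noindent
{\small{\sc Keywords}: Boussinesq equation, Riemann-Hilbert problem, vanishing lemma, global existence, blow-up, disconjugacy.}

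\section{Introduction}
Boussinesq's model of 1872 for long water waves \cite{B1872} is linearly ill-posed. Reversing the sign of its highest derivative leads to the ``good'' Boussinesq equation
\begin{align}\label{good}
\tilde u_{tt}-\tilde u_{xx}+(\tilde u^2)_{xx}+\tilde u_{xxxx}=0,
\end{align}
which is locally well-posed \cite{BS1988}. The substitution $\tilde u(x,t)=\frac12+\frac{4}{\sqrt3}u(3^{-1/4}x,t)$ turns \eqref{good} into $u_{tt}+\frac43(u^2)_{xx}+\frac13u_{xxxx}=0$. We study rapidly decaying real solutions of this equation, written as the system
\begin{align}\label{system}
u_t=v_x,\qquad v_t+\tfrac13u_{xxx}+\tfrac43(u^2)_x=0.
\end{align}
Zakharov \cite{Z1974} found that \eqref{system} is equivalent to $\sL_t=[\sA,\sL]$, where
\begin{align}\label{LA}
\sL=\partial_x^3+2u\partial_x+u_x+v,\qquad \sA=\partial_x^2+\tfrac43u.
\end{align}

Inverse scattering for the ill-posed version of \eqref{system} goes back to Deift, Tomei, and Trubowitz \cite{DTT1982}. For \eqref{system} itself, Charlier and Lenells \cite[Theorem 2.6]{CL} expressed the solution through a $3\times3$ Riemann-Hilbert (RH) problem with a double pole at the origin. Their theorem has three hypotheses: the solution exists, the data are solitonless, and the spectral functions behave generically at $k=0$. They also introduced a simpler row-vector RH problem without a pole, but left its uniqueness open. Their formalism has since been used to compute long-time asymptotics \cite{CLW,WZ}, to construct a Miura transformation \cite{CLmiura}, and to treat the half-line \cite{CLhalf}.

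The existence hypothesis is a real restriction, because solutions of \eqref{good} can blow up. Sufficient conditions for this were given by Kalantarov and Ladyzhenskaya \cite{KL1977} and Sachs \cite{S1990}; see also \cite{BZ2002} for explicit singular solutions. Small solutions of \eqref{good} are global, by work of Linares \cite{L1993} in the energy space and of Harrop-Griffiths \cite{HG} and Chen and Shan \cite{CS} at the optimal regularity. Those theorems concern perturbations of $\tilde u=0$. They do not apply at $\tilde u=\frac12$, where the energy loses its $L^2$ term.

In this paper, we settle the question of global existence for all Schwartz class data for \eqref{system}, and we remove the hypotheses of \cite[Theorem 2.6]{CL}. The results are as follows.
\begin{enumerate}[$-$]
\item Theorem \ref{globalth} shows that solitonless data give global solutions and that all other data lead to blow-up in both time directions. It also gives an elementary test: the data are solitonless if and only if no nontrivial solution of $\sL\varphi=0$ has three real zeros.
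\item Theorem \ref{RHth} shows that for all solitonless data, generic or not, the row-vector RH problem of \cite{CL} has a unique solution for every $(x,t)\in\R^2$ and yields the solution of \eqref{system}. Proposition \ref{allprop} complements this with a representation for arbitrary data up to the blow-up time.
\end{enumerate}
For example, every nonzero solution with $\int_\R u\,dx\ge0$ blows up, however small it is, whereas all data with $u\le0$ and $v=0$ give global solutions, however large they are.

The usual vanishing lemmas for higher-order operators rely on self-adjointness \cite{DTT1982,BDT1988}, which is not available here. We study instead the range of the product of the three components of a solution of the RH problem. This gives uniqueness, and it also shows that certain eigenfunctions are positive. Positivity leads to a factorization of $\sL$ in the manner of P\'olya \cite{P1922}, and then to an a priori bound. The factorization is a form of the Miura transformation of \cite{CLmiura}; a connection of this kind was asked about by Klaus \cite{Klaus}, and the modified equation is known to be globally well-posed in $L^2$ \cite{G2000}. Positivity has been used to describe the range of a Miura map, and to construct global solutions in that range, for the KdV equation \cite{KPST} and the Novikov-Veselov equation \cite{NPT}.

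The harder half of Theorem \ref{globalth} is the blow-up. We have to allow for infinitely many poles, for spectral singularities, and for arbitrary behavior at $k=0$, and no bound on the solution for large $t$ is available. Our starting point is that $\sigma_t=\sA\sigma$ is a heat equation. If $u$ exists for all $t\ge0$, then its heat kernel and the $2\times2$ minors of that kernel are nonnegative \cite{KM1959}. We compute the limit of the kernel along rays $x=2k_0t$ and find an eigenfunction of the adjoint of $\sL$. The positivity inherited by these eigenfunctions forces $\sL$ to be disconjugate. The limit is obtained by a compactness argument, which borrows the scalar function $\delta$ from the Deift-Zhou method \cite{DZ1993} and the use of nonanalytic deformations from \cite{MM2006}.

\subsection{Outline of the paper}
Section \ref{mainsec} contains the statements. Section \ref{specsec} collects the spectral theory and solves the RH problems on the interval of existence. Global existence and Theorem \ref{RHth} are proved in Section \ref{globalsec}. In Section \ref{msec}, we find the large $t$ limit of the eigenfunctions of a solution that exists for all $t\ge0$, and in Section \ref{blowsec} we use it to finish the proof of Theorem \ref{globalth}. The vanishing lemma is proved in the appendix.

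\section{Main results}\label{mainsec}
Throughout, $u_0,v_0\in\mathcal S(\R)$ are real-valued. There is a unique maximal solution $u,v\in C^\infty((T_-,T_+);\mathcal S(\R))$ of \eqref{system} with these data at $t=0$, where $-\infty\le T_-<0<T_+\le\infty$; see Lemma \ref{locallemma}. We write
$$\omega=e^{2\pi i/3},\qquad l_j=\omega^jk,\qquad \Theta(p)=px+p^2t,\qquad \theta_{ij}=\Theta(l_i)-\Theta(l_j).$$
The contour $\Gamma=\R\cup\omega\R\cup\omega^2\R$ is oriented away from $0$, and
$$D_1=\{0<\arg k<\pi/3\},\qquad \Sigma=\{\kappa\neq0:|\arg\kappa|<\pi/3\}.$$

\subsection{The direct problem}
Let $\sL^\dagger=\partial_x^3+2u\partial_x+u_x-v$ be minus the formal adjoint of $\sL$, and put
$$\langle\varphi,\psi\rangle=\varphi_{xx}\psi-\varphi_x\psi_x+\varphi\psi_{xx}+2u\varphi\psi.$$
Then $\partial_x\langle\varphi,\psi\rangle=\psi\sL\varphi+\varphi\sL^\dagger\psi$. For $\kappa\in\bar\Sigma$, the Jost solutions $f,g,f^\dagger,g^\dagger$ are the functions of $(x,t,\kappa)$ determined through Volterra equations by
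\begin{equation}\label{jost}
\begin{aligned}
\sL f&=-\kappa^3f, & f&\sim e^{-\kappa x+\kappa^2t}, & \sL^\dagger f^\dagger&=-\kappa^3f^\dagger, & f^\dagger&\sim e^{-\kappa x-\kappa^2t} && (x\to+\infty),\\
\sL g&=\kappa^3g, & g&\sim e^{\kappa x+\kappa^2t}, & \sL^\dagger g^\dagger&=\kappa^3g^\dagger, & g^\dagger&\sim e^{\kappa x-\kappa^2t} && (x\to-\infty).
\end{aligned}
\end{equation}
We often display only the argument $\kappa$. The spectral functions
\begin{align}\label{abdef}
a(\kappa)=\frac{\langle f(\kappa),g^\dagger(\kappa)\rangle}{3\kappa^2},\qquad b(\kappa)=\frac{\langle g(\kappa),f^\dagger(\kappa)\rangle}{3\kappa^2},\qquad\kappa\in\bar\Sigma\setminus\{0\},
\end{align}
do not depend on $x$ or $t$. In this notation, the scattering matrices of \cite{CL} have the entries
\begin{align}\label{sdef}
s_{ij}(k)=\omega^{j-i}\frac{\langle f(-l_j),g^\dagger(-l_i)\rangle}{3l_i^2},\qquad s^A_{ij}(k)=\frac{\langle g(l_i),f^\dagger(l_j)\rangle}{3l_i^2},
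\end{align}
whenever the arguments lie in $\bar\Sigma\setminus\{0\}$. The reflection coefficients are
$$r_1(k)=\frac{s_{12}(k)}{s_{11}(k)}\quad(k>0),\qquad r_2(k)=\frac{s^A_{12}(k)}{s^A_{11}(k)}\quad(k<0).$$

\begin{definition}
The data $u_0,v_0$ are {\it solitonless} if $a$ and $b$ have no zeros in $\bar\Sigma\setminus\{0\}$. The operator $\sL$ is {\it disconjugate} if every nontrivial real solution of $\sL\varphi=0$ has at most two zeros on $\R$, counted with multiplicity.
\end{definition}

Since $s_{11}(k)=a(-\omega k)$ and $s^A_{11}(k)=b(\omega k)$, and since $a$ and $b$ commute with complex conjugation, the first condition is exactly \cite[Assumption 2.1]{CL}. We give names to the solutions of $\sL G=0$ and $\sL^\dagger H=0$ that tend to $1$ as $x\to-\infty$:
$$G(x,t)=g(x,t,0),\qquad H(x,t)=g^\dagger(x,t,0).$$

\subsubsection{Statement of the first theorem}

\begin{theorem}[Global existence and blow-up]\label{globalth}
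For real $u_0,v_0\in\mathcal S(\R)$, the following are equivalent:
\begin{enumerate}[$(i)$]
\item The data $u_0,v_0$ are solitonless.
\item The operator $\sL$ is disconjugate at $t=0$.
\item $G(x,0)>0$ and $H(x,0)>0$ for all $x\in\R$.
\item $T_+=+\infty$.
\item $T_-=-\infty$.
\end{enumerate}
If these conditions hold, then $\sup_{t\in\R}(\|u(t)\|_{H^1}+\|v(t)\|_{L^2})<\infty$. If they fail, then $\|u(t)\|_{L^\infty}$ is unbounded as $t$ approaches either of the finite times $T_\pm$.
\end{theorem}
\begin{proof}
See Section \ref{blowsec}.
\end{proof}

\subsection{The inverse problem}
Let
$$\mathcal A=\begin{pmatrix}0&0&1\\1&0&0\\0&1&0\end{pmatrix},\qquad\mathcal B=\begin{pmatrix}0&1&0\\1&0&0\\0&0&1\end{pmatrix}.$$
The jump matrix $V(x,t,k)$ is given for $k>0$ and $k<0$, respectively, by
$$\begin{pmatrix}1&-r_1e^{-\theta_{21}}&0\\ \bar r_1e^{\theta_{21}}&1-|r_1|^2&0\\0&0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1-|r_2|^2&-\bar r_2e^{-\theta_{21}}&0\\ r_2e^{\theta_{21}}&1&0\\0&0&1\end{pmatrix},$$
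and on the rest of $\Gamma\setminus\{0\}$ by $V(k)=\mathcal AV(\omega k)\mathcal A^{-1}$. The following is \cite[RH problem 2.12]{CL}.

\begin{RHproblem}[RH problem for $n$]\label{RHn}
Find a row vector $n=(n_1,n_2,n_3)$ such that:
\begin{enumerate}[(a)]
\item $n(x,t,\cdot)$ is analytic in $\C\setminus\Gamma$.
\item $n$ has continuous boundary values $n_+$ and $n_-$ on the left and right sides of $\Gamma\setminus\{0\}$, and $n_+=n_-V$.
\item $n=(\omega,\omega^2,1)+O(k^{-1})$ as $k\to\infty$.
\item $n=O(1)$ as $k\to0$.
\end{enumerate}
\end{RHproblem}

\subsubsection{Statement of the second theorem}

\begin{theorem}[Global solution of \eqref{system} via inverse scattering]\label{RHth}
Let $u_0,v_0\in\mathcal S(\R)$ be solitonless. Then RH problem \ref{RHn} has exactly one solution for each $(x,t)\in\R^2$, and
\begin{align}\label{recover}
u=-\frac32\frac{\partial}{\partial x}\lim_{k\to\infty}k(n_3-1),\qquad v=-\frac32\frac{\partial}{\partial t}\lim_{k\to\infty}k(n_3-1)
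\end{align}
belong to $C^\infty(\R;\mathcal S(\R))$ and solve \eqref{system} with initial data $u_0,v_0$.
\end{theorem}
\begin{proof}
See Section \ref{RHproofsec}.
\end{proof}

For data that are not solitonless, one can enclose all singularities in a large circle, a device due to Zhou and Deift; see \cite{DZ1991}. Fix $R>0$ such that $ab\neq0$ for $|\kappa|\ge R$. Let $J(k)$ be the matrix \eqref{Jdef} below, which involves only the initial data, and let $\Lambda=\diag(\Theta(l_1),\Theta(l_2),\Theta(l_3))$.

\begin{proposition}[Arbitrary data]\label{allprop}
Let $u_0,v_0\in\mathcal S(\R)$ and $(x,t)\in\R\times(T_-,T_+)$. There is exactly one row vector $n$, analytic and continuous up to the boundary in the disk $|k|<R$ and in each component of $\{|k|>R\}\setminus\Gamma$, such that
$$n_+=n_-V\ \text{ on }\Gamma\cap\{|k|>R\},\qquad n_{\rm out}=n_{\rm in}e^{\Lambda}Je^{-\Lambda}\ \text{ on }|k|=R,$$
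$n(k)=\omega n(\omega k)\mathcal A^{-1}$, and $n=(\omega,\omega^2,1)+O(k^{-1})$ as $k\to\infty$. It satisfies \eqref{recover}.
\end{proposition}
\begin{proof}
See Section \ref{allsec}.
\end{proof}

\subsection{Corollaries}
Theorem \ref{globalth} shows that the existence hypothesis in \cite[Theorem 2.6]{CL} is always fulfilled. Hence, for generic solitonless data, the $3\times3$ RH problem of that theorem is also uniquely solvable for all $x\in\R$ and $t\ge0$. The next two consequences are proved in Section \ref{corsec}.

\begin{corollary}[Blow-up for nonnegative mass]\label{masscor}
If $(u_0,v_0)\neq(0,0)$ and $\int_\R u_0\,dx\ge0$, then $T_+$ and $T_-$ are finite.
\end{corollary}

\begin{corollary}[Data at rest]\label{restcor}
If $v_0=0$, then the solution is global if and only if $-\partial_x^2-\frac12u_0\ge0$ as an operator on $L^2(\R)$.
\end{corollary}

All of these statements carry over to solutions of \eqref{good} with $\tilde u(\cdot,0)\in\frac12+\mathcal S(\R)$ and $\tilde u_t(\cdot,0)\in\partial_x\mathcal S(\R)$, by the substitution given in the introduction.

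\begin{remark}[The role of decay]
The functions $u=\frac32\partial_x^2\log(x^2+2t)$ and $v=\frac32\partial_x\partial_t\log(x^2+2t)$ solve \eqref{system} for all $t>0$ and blow up as $t\downarrow0$. They are $O(x^{-2})$ and lie in every Sobolev space. So the equivalence of $(iv)$ and $(v)$ fails without a decay assumption.
\end{remark}

\section{Spectral analysis}\label{specsec}
\subsection{Preliminaries}
We begin with the standard local theory.

\begin{lemma}[Local existence]\label{locallemma}
There is a unique maximal solution $u,v\in C^\infty((T_-,T_+);\mathcal S(\R))$. If $T_+$ or $T_-$ is finite, then $\|u(t)\|_{L^\infty}$ is unbounded near that time. The quantities $\int u\,dx$ and $\mathcal H=\int(\frac12v^2+\frac16u_x^2-\frac49u^3)\,dx$ are conserved.
\end{lemma}
\begin{proof}
The linear part of \eqref{system} is solved by the Fourier multiplier
$$\begin{pmatrix}\cos\tau&i\sqrt3\,\xi^{-1}\sin\tau\\ i\xi\sin\tau/\sqrt3&\cos\tau\end{pmatrix},\qquad\tau=\frac{\xi^2t}{\sqrt3},$$
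which is a strongly continuous group on $H^{s+1}\times H^s$ for $s\ge0$. The map $u\mapsto(u^2)_x$ is locally Lipschitz from $H^{s+1}$ to $H^s$, and $\|(u^2)_x\|_{H^s}\le C\|u\|_{L^\infty}\|u\|_{H^{s+1}}$. Contraction and Gronwall's inequality give a unique solution, which stays in all these spaces as long as $\|u\|_{L^\infty}$ is bounded.

The pair $(1+x^2)^{j/2}(u,v)$ solves a linear system with the same principal part, whose forcing involves only derivatives of $u,v$ with weights of order $j-1$. Using bounded approximations of the weight, Gronwall's inequality and induction on $j$ give rapid decay. The conservation laws follow by integration by parts.
\end{proof}

The system \eqref{system} has the two symmetries
\begin{align}\label{symm}
(u,v)(x,t)\mapsto(u,-v)(x,-t),\qquad(u,v)(x,t)\mapsto(u,-v)(-x,t).
\end{align}
The first exchanges $(f,g)$ with $(f^\dagger,g^\dagger)$, and the second exchanges $(f,f^\dagger)$ with $(g,g^\dagger)$. Each of them exchanges $a$ with $b$.

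For $\lambda\in\C$, consider the Lax pair and its adjoint:
\begin{align}
\sL\varphi&=\lambda\varphi, &\varphi_t&=\sA\varphi,\label{lax}\\
\sL^\dagger\psi&=-\lambda\psi, &\psi_t&=-\sA\psi.\label{laxadj}
\end{align}
A solution of \eqref{lax} is determined by its Cauchy data $(\varphi,\varphi_x,\varphi_{xx})^T$ at one point. The matrix $\mathcal E(x,t,\lambda)$ that carries the Cauchy data from $(0,0)$ to $(x,t)$ is entire in $\lambda$. It has determinant $1$, because the first-order form of \eqref{lax} is traceless.

If $\varphi_1,\varphi_2$ solve \eqref{lax}, then a computation shows that $W(\varphi_1,\varphi_2)=\varphi_1\varphi_{2x}-\varphi_{1x}\varphi_2$ solves \eqref{laxadj}, and the same is true with the two systems interchanged. Moreover, $\langle\varphi_3,W(\varphi_1,\varphi_2)\rangle$ is the Wronskian of $\varphi_1,\varphi_2,\varphi_3$. Thus $\langle\cdot,\cdot\rangle$ is a nondegenerate pairing, independent of $(x,t)$, between the two solution spaces. If $\{\varphi_j\}$ and $\{\psi_j\}$ are dual bases, then at a fixed time
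\begin{align}\label{Kdef}
K(x,y)=\sum_{j=1}^3\varphi_j(x)\psi_j(y)
\end{align}
is the Cauchy function: in either variable it has Cauchy data $(0,0,1)^T$ at $x=y$. It is entire in $\lambda$.

We also use the classical asymptotics for equations with rapidly decaying coefficients. If the cube roots of $\lambda$ have distinct real parts, then for each nontrivial solution of $\sL\varphi=\lambda\varphi$ there are a cube root $l$ and a constant $c\ne0$ with
\begin{align}\label{levinson}
e^{-lx}(\varphi,\varphi_x,\varphi_{xx})\to c(1,l,l^2),\qquad x\to+\infty.
\end{align}
If $\lambda=0$, then at each end of the line $\varphi$ differs by a rapidly decaying function from a nonzero polynomial of degree at most two.

\subsection{The Jost solutions}
The following facts are taken from \cite[Section 3]{CL}; they hold for all Schwartz class data. The Jost solutions are analytic for $\kappa\in\Sigma$ and smooth for $\kappa\in\bar\Sigma$, including $\kappa=0$, and they commute with complex conjugation. The relative errors in \eqref{jost} decay rapidly, as do their derivatives in $x$ and $\kappa$. As $\kappa\to\infty$ with $t$ fixed,
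\begin{align}\label{jostinfty}
\partial_x^if=(-\kappa)^ie^{-\kappa x+\kappa^2t}(1+O(\kappa^{-1})),\qquad i=0,1,2,
\end{align}
uniformly for $x\in\R$, and likewise for the other three solutions. Also $a,b=1+O(\kappa^{-1})$, while $s_{12}$ and $s^A_{12}$ are smooth and decay rapidly at infinity. Finally, the cofactor relations between $s$ and $s^A$ read
\begin{align}\label{unitarity}
|a(ke^{\pm i\pi/3})|^2=b(k)+|s_{12}(k)|^2,\qquad|b(ke^{\pm i\pi/3})|^2=a(k)+|s^A_{12}(-k)|^2,\qquad k>0.
\end{align}

The function $(\partial_t-\sA)f$ solves the same equation in $x$ as $f$, and it is $e^{-\kappa x}$ times a function that decays rapidly at $+\infty$. By uniqueness for the Volterra equation, it vanishes. In this way we see that $f,g$ solve \eqref{lax} and that $f^\dagger,g^\dagger$ solve \eqref{laxadj}. In particular, \eqref{abdef} and \eqref{sdef} are independent of $t$. Put
$$k_*=\sup\big(\{0\}\cup\{k>0:a(k)b(k)=0\}\big)<\infty.$$
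Then $a,b>0$ on $(k_*,\infty)$. By \eqref{unitarity}, $a$ and $b$ have no zeros on $\partial\Sigma\cap\{|\kappa|>k_*\}$, and
\begin{align}\label{rless1}
|r_1(k)|<1,\qquad|r_2(-k)|<1,\qquad k>k_*.
\end{align}

\begin{lemma}[Real zeros]\label{realzerolemma}
Let $k>0$. If $a(k)=0$, then $g^\dagger(\cdot,t,k)$ changes sign. If $b(k)=0$, then $g(\cdot,t,k)$ changes sign.
\end{lemma}
\begin{proof}
The functions $f^\dagger(ke^{\pm i\pi/3})$ are independent solutions of $\sL^\dagger\psi=k^3\psi$. Letting $x\to+\infty$ shows that they pair to zero with $f(k)$, so they span its annihilator. If $a(k)=0$, it follows that $g^\dagger(k)=\re(cf^\dagger(ke^{i\pi/3}))$ with $c\ne0$, and this function oscillates as $x\to+\infty$. The second claim follows by \eqref{symm}.
\end{proof}

\subsection{The functions $m$ and $n$}
For $k\in\bar D_1\setminus\{0\}$, away from the zeros of the denominators, define three solutions of \eqref{lax} with $\lambda=k^3$ by
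\begin{align}\label{phidef}
\varphi_1=f(-l_1),\qquad\varphi_2=\frac{W(g^\dagger(-l_1),f^\dagger(l_3))}{(l_1-l_3)a(-l_1)},\qquad\varphi_3=\frac{g(l_3)}{b(l_3)}.
\end{align}
For $k\in D_1$, it follows from \eqref{abdef} and \eqref{levinson} that $\varphi_je^{-\Theta(l_j)}\to1$ as $x\to+\infty$. So the Wronskian of the $\varphi_j$ is the Vandermonde determinant of the $l_j$, a nonzero multiple of $k^3$. By \eqref{jostinfty},
\begin{align}\label{phiinfty}
\partial_x^i\varphi_j=l_j^ie^{\Theta(l_j)}(1+O(k^{-1})),\qquad k\to\infty,\quad i=0,1,2,
\end{align}
uniformly in $x$. We assemble the $\varphi_j$ into a single meromorphic function $\Phi(x,t,p)$ of $p\in\C\setminus\Gamma$ by requiring that $\Phi(l_j)=\varphi_j$ for $k\in D_1$ and that $\Phi(\bar p)=\overline{\Phi(p)}$. Set
\begin{align}\label{mdef}
m(p)=\Phi(p)e^{-\Theta(p)},\qquad m_j(k)=m(l_j),\qquad n_j(k)=\omega^jm_j(k).
\end{align}
We have $\Phi(p)=f(-p)$ in $-\Sigma$ and $\Phi(p)=g(p)/b(p)$ in $\Sigma$. Hence $m$ jumps only across the union $\Gamma'$ of the four nonreal rays of $\Gamma$. By construction,
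\begin{align}\label{nsymm}
n(k)=\omega n(\omega k)\mathcal A^{-1}=\overline{n(\bar k)}\mathcal B.
\end{align}

Formula \eqref{phidef} is the scalar form of \cite[Lemma 4.7]{CL}, so $n=(\omega,\omega^2,1)M$, where $M$ is the matrix eigenfunction of that paper. We quote two of its properties, both valid for arbitrary data. First, by \cite[Lemma 4.3]{CL},
\begin{align}\label{minfty}
m(p)=1+\frac{2}{3p}\int_x^\infty u(y,t)\,dy+O(p^{-2}),\qquad p\to\infty,
\end{align}
which implies \eqref{recover}. Second, by \cite[Lemma 4.6]{CL} and continuity, $n_+=n_-V$ at $t=0$ wherever the denominators in \eqref{phidef} are nonzero. This is a linear relation with constant coefficients among solutions of \eqref{lax}, so it persists for all $t$. Combined with \eqref{nsymm}, it shows that the boundary values from $D_1$ satisfy, for $|k|>k_*$,
\begin{align}
m_2&=\overline{m_1}-\omega^2r_1(k)e^{-\theta_{21}}m_1, &&\arg k=0,\label{bc1}\\
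m_3&=\overline{m_2}+\omega^2\overline{r_2(\omega k)}e^{-\theta_{32}}m_2, &&\arg k=\pi/3.\label{bc2}
\end{align}
The exponentials in these relations have modulus one.

\begin{proposition}[Solution of the RH problem]\label{nprop}
If the data are solitonless, then \eqref{mdef} is the unique solution of RH problem \ref{RHn} for each $(x,t)\in\R\times(T_-,T_+)$.
\end{proposition}
\begin{proof}
Here $k_*=0$, so uniqueness follows from \eqref{rless1} and Proposition \ref{vanishing}. It remains to verify that $n$ is bounded at $0$.

The function $\kappa^2a(\kappa)$ has an asymptotic power series at $0$. So either $1/a$ is bounded near $0$, or $a=O(\kappa)$. Suppose that $a=O(\kappa)$. Since $b>0$ on $(0,\infty)$, \eqref{unitarity} gives $s_{12}=O(k)$. Replace $f$ and $g^\dagger$ in \eqref{sdef} by their Taylor series at $\kappa=0$. This defines all nine $s_{ij}$ as formal Laurent series. They satisfy $s_{i+1,j+1}(k)=s_{ij}(\omega k)$, with indices modulo $3$, and the coefficients of $s_{21}$ are conjugate to those of $s_{12}$. Hence every $s_{ij}$ is $O(k)$.

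On the other hand, the determinant of the matrix $\langle f(-l_j),g^\dagger(-l_i)\rangle$ is the product of the formal Wronskians of the $f(-l_j)$ and of the $g^\dagger(-l_i)$. These are independent of $x$. Letting $x\to\pm\infty$ in each coefficient, we find that they are nonzero multiples of $k^3$. Thus $\det(s_{ij})$ is a nonzero constant, a contradiction.

So $1/a$ is bounded near $0$, and by \eqref{symm} so is $1/b$. By \eqref{phidef}, $m_1$ and $m_3$ are bounded as $k\to0$ in $\bar D_1$, and $m_2=c/k+O(1)$ for some $c=c(x,t)$. Since $|m_2|\le2|m_1|$ for $k>0$ by \eqref{bc1}, we have $c=0$.
\end{proof}

\subsection{Proof of Proposition \ref{allprop}}\label{allsec}
Let $P(k)$ and $\mathcal W(x,t,k)$ be the matrices whose $j$th columns are $\omega^j(1,l_j,l_j^2)^T$ and $\omega^j(\Phi,\Phi_x,\Phi_{xx})^T(l_j)$, respectively, and put
\begin{align}\label{Jdef}
J(k)=P(k)^{-1}\mathcal W(0,0,k).
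\end{align}
Let $\mathcal M=\mathcal We^{-\Lambda}$ for $|k|>R$, and let $\mathcal M=\mathcal E(x,t,k^3)Pe^{-\Lambda}$ for $|k|<R$. Since $\mathcal W=\mathcal EPJ$, every row of $\mathcal M$ has the required jumps and symmetry. The first row has the required normalization and satisfies \eqref{recover}.

If $\tilde n$ is the difference of two solutions, then $\tilde n\mathcal M^{-1}$ has no jumps and at most a double pole at $0$. It is invariant under $k\mapsto\omega k$, so it is entire. By \eqref{phiinfty} it tends to $0$ at infinity. Hence $\tilde n=0$. \qed

\section{Disconjugacy and global existence}\label{globalsec}
We say that $(\mathrm P_t)$ holds if $G(\cdot,t)>0$ and $H(\cdot,t)>0$. Letting $x\to-\infty$ shows that $\langle G,H\rangle=0$. If $(\mathrm P_t)$ holds and $\sL\varphi=\lambda\varphi$, it follows that
$$y_1=\varphi/G,\qquad y_2=W(G,\varphi)/H,\qquad y_3=\langle\varphi,H\rangle$$
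satisfy a cyclic system with positive coefficients $\alpha_j$:
\begin{align}\label{cyclic}
y_1'=\alpha_1y_2,\quad y_2'=\alpha_2y_3,\quad y_3'=\lambda\alpha_3y_1,\qquad(\alpha_1,\alpha_2,\alpha_3)=\Big(\frac H{G^2},\frac G{H^2},GH\Big).
\end{align}

\begin{lemma}[Disconjugacy]\label{disclemma}
$(\mathrm P_t)$ holds if and only if $\sL$ is disconjugate at time $t$.
\end{lemma}
\begin{proof}
If $(\mathrm P_t)$ holds, apply Rolle's theorem to \eqref{cyclic} with $\lambda=0$.

Conversely, let $\sL$ be disconjugate, and let $K$ be the Cauchy function for $\lambda=0$. Then $K(x,y)>0$ for $x\ne y$. We have $\langle K(\cdot,y),H\rangle=H(y)$ and $\langle G,K(x,\cdot)\rangle=G(x)$. Evaluating these pairings at $-\infty$ gives
$$K(x,y)=\tfrac12H(y)x^2+O(|x|)\quad(x\to-\infty),\qquad K(x,y)=\tfrac12G(x)y^2+O(|y|)\quad(y\to-\infty).$$
So $G,H\ge0$. Suppose that $H(x_0)=0$ or $G(x_0)=0$. In the second case $G$ is a multiple of $K(\cdot,x_0)$, so in both cases $K(x,x_0)=O(|x|)$ as $x\to-\infty$. Choose $y\neq x_0$ with $H(y)>0$. For small $\epsilon>0$, the solution $K(\cdot,x_0)-\epsilon K(\cdot,y)$ is negative near $-\infty$ and at $x_0$, and positive at $x_0\pm1$. It therefore has three zeros, a contradiction.
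\end{proof}

\begin{lemma}[Positivity excludes solitons]\label{Ptosol}
If $(\mathrm P_t)$ holds for one $t$, then the data are solitonless.
\end{lemma}
\begin{proof}
Take $\varphi=e^{-\kappa^2t}g(\kappa)$ and $\lambda=\kappa^3$ in \eqref{cyclic}, so that $(y_1,y_2,y_3)\sim(1,\kappa,\kappa^2)e^{\kappa x}$ as $x\to-\infty$. If $\kappa>0$, then the $y_j$ stay positive, and $b(\kappa)\ne0$ by Lemma \ref{realzerolemma}. By \eqref{symm}, also $a(\kappa)\ne0$. Thus $k_*=0$, and there are no zeros on $\partial\Sigma\setminus\{0\}$.

By symmetry, it remains to show that $b(\kappa)\ne0$ when $\gamma:=3\arg\kappa\in(0,\pi)$. Let $(-\infty,x_0)$ be the maximal interval on which
$$I_1=\im(\bar y_1y_2),\qquad I_2=\im(\bar y_2y_3),\qquad I_3=\im(\lambda\bar y_3y_1)$$
are all positive. On this interval, the angles $\beta_j=\arg(y_j'/y_j)$ lie in $(0,\pi)$. Their sum is congruent to $\gamma$ modulo $2\pi$ and tends to $\gamma$ at $-\infty$, so it equals $\gamma$. In particular, $\beta_i+\beta_j\in(0,\pi)$ for $i\ne j$. It follows that
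$$I_1'=\alpha_2\im(\bar y_1y_3),\qquad I_2'=\alpha_3\im(\lambda\bar y_2y_1),\qquad I_3'=\alpha_1\im(\lambda\bar y_3y_2)$$
are positive. Hence $x_0=+\infty$.

Now let $l$ be the root in \eqref{levinson}. Since $G$ and $H$ are asymptotic to nonzero polynomials, $y_j'/y_j\to l$ as $x\to+\infty$ for each $j$. The three angles therefore have a common limit, which must be $\gamma/3$. So $l=\kappa$, and evaluating \eqref{abdef} at $+\infty$ gives $b(\kappa)\ne0$.
\end{proof}

\begin{lemma}[Absence of solitons gives positivity]\label{soltoP}
If the data are solitonless, then $(\mathrm P_t)$ holds for all $t\in(T_-,T_+)$.
\end{lemma}
\begin{proof}
By Proposition \ref{nprop} and \eqref{nsymm}, Lemma \ref{productlemma} applies to $n$. The product $n_1n_2n_3=m_1m_2m_3$ tends to $1$ at infinity, so its real part is nonnegative in $D_1$. For $k>0$, $m_3$ is real, and $\re(m_1m_2)\ge(1-|r_1|)|m_1|^2$ by \eqref{bc1}. The analytic function $m_1$ cannot vanish on a boundary interval. Hence $m_3\ge0$, that is, $g(x,t,k)\ge0$ for $k>0$.

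Letting $k\to0$ gives $G\ge0$. Since $G_t=\sA G$ and $G\to1$ as $x\to-\infty$, the strong maximum principle gives $G>0$. By \eqref{symm}, also $H>0$.
\end{proof}

\begin{proposition}[Global existence]\label{globalprop}
If the data are solitonless, then $T_\pm=\pm\infty$ and $(u,v)$ is bounded in $H^1\times L^2$.
\end{proposition}
\begin{proof}
By Lemma \ref{soltoP}, the functions $w=G_x/G$ and $z=H_x/H$ are smooth. They are $O(|x|^{-1})$ at infinity. Dividing $\langle G,H\rangle=0$ by $GH$ yields the Miura relation
\begin{align}\label{miura}
-2u=(w+z)_x+Q,\qquad Q=w^2-wz+z^2\ge\tfrac14(w+z)^2.
\end{align}
Thus $\int Q\,dx=-2\int u_0\,dx$ for all $t$. Multiplying \eqref{miura} by $u$ and integrating gives $\|u\|_{L^2}^2\le C\|u\|_{H^1}$, with $C$ independent of $t$. Consequently,
$$\int|u|^3dx\le\|u\|_{L^2}^{5/2}\|u_x\|_{L^2}^{1/2}\le C\|u\|_{H^1}^{7/4}.$$
Conservation of $\mathcal H$ now gives $\|u\|_{H^1}^2+\|v\|_{L^2}^2\le C(1+\|u\|_{H^1}^{7/4})$. So these norms are bounded, and Lemma \ref{locallemma} applies.
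\end{proof}

\subsection{Proof of Theorem \ref{RHth}}\label{RHproofsec}
Combine Propositions \ref{nprop} and \ref{globalprop} with \eqref{minfty}. \qed

\section{The function $m$ for large $t$}\label{msec}
In this section, the data are arbitrary and we assume that $T_+=\infty$. Let $\sZ$ be the set of all $p$ with $|p|>k_*$ such that $p^3=-\kappa^3$ for a zero $\kappa$ of $a$, or $p^3=\kappa^3$ for a zero $\kappa$ of $b$. This set contains the poles of $m$ in $|p|>k_*$. It is invariant under conjugation and under multiplication by $\omega$, it does not meet $\Gamma$, and it has finitely many points in $|p|\ge\rho$ for each $\rho>k_*$.

Call $k_0>k_*$ {\it admissible} if
\begin{align}\label{admissible}
\re p\ne k_0,\qquad\re\big((p+k_0)^2\big)\ne0,\qquad p+p'\ne-2k_0\qquad\text{for all }p,p'\in\sZ.
\end{align}
This excludes only countably many values. We fix an admissible $k_0$ and study $m$ on the ray $x=2k_0t$, where $\Theta(p)=t(p+k_0)^2-tk_0^2$. Put $E(p)=\re((p+k_0)^2)$. If $p,q,q'$ are the three cube roots of one number, then
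\begin{align}\label{Ediff}
E(p)-E(q)=2(k_0-\re q')\re(p-q).
\end{align}
Choose $k_*<\rho_0<\rho_1<\rho_2<k_0$ such that $\sZ$ does not meet $\rho_0\le|p|\le\rho_2$, and let $\sZ_0=\sZ\cap\{|p|>\rho_0\}$. Unless otherwise indicated, sums over $q$ run over $q\in\{\omega p,\omega^2p\}$.

\subsection{Two changes of basis}
In the disk $|p|\le k_*$ we have no control of the singularities of $\Phi$. We replace $\Phi$ there by a family of solutions that is regular but not analytic.

\begin{lemma}[A basis in the disk]\label{disklemma}
There are solutions $\tilde\Phi(x,t,p)$ of \eqref{lax} with $\lambda=p^3$, of class $C^1$ in $p$ for $|p|\le\rho_2$, such that for $p\notin\Gamma$
\begin{align}
\dbar_p\tilde\Phi(p)&=\sum_{\re q<\re p}c_1(p,q)\tilde\Phi(q), &&|p|\le\rho_2,\label{dbarPhi}\\
\tilde\Phi(p)-\Phi(p)&=\sum_{\re q<\re p}c_2(p,q)\Phi(q), &&\rho_0\le|p|\le\rho_2.\label{PhiPhi}
\end{align}
The coefficients $c_1,c_2$ are bounded and independent of $(x,t)$.
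\end{lemma}
\begin{proof}
Since $\mathcal E$ is entire in $\lambda$, it suffices to construct $\tilde\Phi$ at $t=0$ on a half-line $[X,\infty)$ with $X\ge1$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $x,y\ge X$, define a Green's function for $\partial_x^3-p^3$ by
$$\mathcal G(x,y,p)=\sum_{q\in\{p,\omega p,\omega^2p\}}\big(\chi(y\re(p-q))-1_{y>x}\big)\frac{e^{q(x-y)}}{3q^2},$$
and let $\mathcal G_j=e^{-p(x-y)}\partial_x^j\mathcal G$ for $j=0,1,2$.

If $|p|y\le\frac12$, then the cutoffs vanish and $\mathcal G$ is the Volterra kernel, which is entire in $p$. If $|p|y\ge\frac12$, then $|q|^{-1}\le2y$, and $(y-x)\re(p-q)\le2$ in every nonzero term. In both cases $|\mathcal G_j|\le Cy^2$, and the derivatives of $\mathcal G_j$ of order at most two in $(p,\bar p)$ are $O((x+y)^4)$. Moreover, $\dbar_p\mathcal G_j$ is $O(y^3)$ and vanishes for $|p|y\le\frac12$. The constants do not depend on $X$. Both $\mathcal G_j$ and $\dbar_p\mathcal G_j$ tend to $0$ as $x\to+\infty$.

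Let $c=u_0'+v_0$, and consider the equation
$$h(x)=-2pu_0(x)-c(x)-\int_X^\infty\big(2u_0(x)\mathcal G_1(x,y,p)+c(x)\mathcal G_0(x,y,p)\big)h(y)\,dy$$
in $L^1([X,\infty),y^4dy)$. For large $X$, the integral operator has norm at most $\frac12$ and is $C^1$ in $p$. So there is a unique solution $h$. It is $C^1$ in $p$, and the equation shows that it decays rapidly in $x$, uniformly in $p$. Applying $\dbar_p$ and using the support of $\dbar_p\mathcal G_j$, we find that $\|\dbar_ph\|=O(|p|^\nu)$ for every $\nu$. The function
$$\tilde\Phi=e^{px}\Big(1+\int_X^\infty\mathcal G_0(x,y,p)h(y)\,dy\Big)$$
solves $\sL\tilde\Phi=p^3\tilde\Phi$. By dominated convergence, $e^{-px}\partial_x^j\tilde\Phi\to p^j$ and $e^{-px}\dbar_p\tilde\Phi\to0$ as $x\to+\infty$. In particular, the Wronskian of $\tilde\Phi(p),\tilde\Phi(\omega p),\tilde\Phi(\omega^2p)$ is a nonzero multiple of $p^3$.

Now $\dbar_p\tilde\Phi$ solves the same differential equation, and its Cauchy data at $X$ are $O(|p|^3)$. So its coefficients in this basis are bounded. Its behavior at $+\infty$ allows only terms with $\re q<\re p$, which proves \eqref{dbarPhi}. Similarly, $\tilde\Phi(p)-\Phi(p)=o(e^{px})$ as $x\to+\infty$. On the annulus, $\Phi$ has bounded Cauchy data and a Wronskian bounded away from zero. This gives \eqref{PhiPhi}.
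\end{proof}

\begin{lemma}[Bases near the poles]\label{polelemma}
There are integers $d(\zeta)=d(\bar\zeta)$, $\zeta\in\sZ_0$, with sum zero, and meromorphic coefficients $c_3$ independent of $(x,t)$, such that
\begin{align}\label{hatPhi}
\hat\Phi(p)=(p-\zeta)^{d(\zeta)}\Big(\Phi(p)+\sum_{E(q)<E(p)}c_3(p,q)\Phi(q)\Big)
\end{align}
is analytic for $p$ near $\zeta$, for each $\zeta\in\sZ_0$.
\end{lemma}
\begin{proof}
Let $k_1\in\sZ_0\cap D_1$. By \eqref{admissible} and \eqref{Ediff}, the numbers $E(l_j)$ are distinct for $k$ near $k_1$. Identify solutions with their Cauchy data at $(0,0)$, and treat the $\varphi_j$ in order of increasing $E(l_j)$.

Suppose that the earlier ones have been replaced by analytic vectors that are independent at $k_1$. Complete these to an analytic basis, and subtract from the next $\varphi_j$ its components along the earlier vectors. Then multiply by the power of $l_j(k)-l_j(k_1)$ that makes the remainder analytic and nonzero at $k_1$. After three steps we have an analytic basis. Both its Wronskian and that of the $\varphi_j$ are analytic and nonzero at $k_1$, so the three exponents add up to zero. The remaining points of $\sZ_0$ are handled by conjugation.
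\end{proof}

\subsection{Asymptotics of $m$ as $t\to\infty$}
Define $B(p)=\prod_{\zeta\in\sZ_0}(p-\zeta)^{d(\zeta)}$ and
$$\delta(p)=\exp\bigg\{\frac1{2\pi i}\int_{k_0}^\infty\log(1-|r_1(s)|^2)\Big(\frac1{s-\omega p}-\frac1{s-\omega^2p}\Big)ds\bigg\}.$$
Both functions are positive on $\R$ and tend to $1$ as $p\to+\infty$. The real part of the exponent is a difference of Poisson integrals, so $\delta^{\pm1}$ are bounded. The function $\delta$ jumps only across the rays $\omega^{\pm1}[k_0,\infty)$. There its boundary value from outside $-\Sigma$ is $1-|r_1(|p|)|^2$ times its boundary value from inside.

\begin{proposition}[Limit of $m$ along a ray]\label{limitprop}
Let $x=2k_0t$ and $t\to\infty$. Then:
\begin{enumerate}[$(a)$]
\item $m\to\delta/B$ locally uniformly in $\{|p|>\rho_0\}\setminus(\Gamma'\cup\sZ_0)$.
\item $m$ stays uniformly bounded on each subset of $\{|p|\ge k_0\}$ that has positive distance from $\Gamma'\cup\sZ_0$.
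\item Near each $\zeta\in\sZ_0$, the function $\hat m=\hat\Phi e^{-\Theta}$ converges uniformly to an analytic function that is nonzero at $\zeta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Pi$ be a polynomial, independent of $t$ and with zeros only in $\sZ_0$, such that $\Pi m$ has no poles in $|p|>\rho_0$. Take $R>k_0$ so large that $\sZ_0\subset\{|p|<R\}$ and $|r_j(k)|\le\epsilon$ for $|k|\ge R$, where $\epsilon$ is a small absolute constant. Put
$$\Omega=\{\rho_0<|p|<3R\},\qquad N=N(t)=1+\int_\Omega|\Pi m|\,dA,\qquad\Delta(p)=\dist(p,\Gamma').$$
We will bound $m/N$ and then identify its limit points. Constants $C$ are independent of $t$. We write $\mathcal Th(p)=\frac1\pi\int\frac{h(z)}{p-z}dA(z)$. If $h$ is supported in a fixed disk, then $(1+|p|)|\mathcal Th|$ is bounded by $C\|h\|_{L^3}$, and also by $C\sup|h|\dist(\cdot,\Gamma)^{1/2}$.

\smallskip
{\it Step 1: Compact subsets of $\Omega$.} We claim that on such sets
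\begin{align}\label{mbound}
|\Pi m|\le CN\Delta^{-1/2}.
\end{align}
The mean value property gives $|\Pi m|\le CN\Delta^{-2}$, which suffices away from $\Gamma'$. Let $0\le\chi\in C_c^\infty((\rho_0,3R))$. Extend $\chi$ to a smooth function, supported close to the real axis, with $\dbar\chi=O(|\im k|^4)$. If $h$ is analytic in $D_1$ near the support of $\chi$ and continuous up to $\R$, then
\begin{align}\label{stokes}
\int_\R\chi h\,dk=2i\int_{D_1}h\,\dbar\chi\,dA.
\end{align}
Take $h=m_1m_2$. By \eqref{bc1}, $\re(m_1m_2)\ge(1-|r_1|)|m_1|^2$ and $|m_2|\le2|m_1|$. In view of \eqref{rless1}, we obtain
$$\int_\R\chi(|m_1|^2+|m_2|^2)\,dk\le CN^2.$$
The Cauchy-Pompeiu formula for $\chi m_j$ and the Cauchy-Schwarz inequality now give $|\chi m_j|\le CN|\im k|^{-1/2}$ in $D_1$ for $j=1,2$. The same argument with \eqref{bc2} bounds $m_2$ and $m_3$ near $\arg k=\pi/3$. Together with conjugation, this covers both sides of each ray of $\Gamma'$ and proves \eqref{mbound}.

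\smallskip
{\it Step 2: Large $p$.} Let $\eta_\infty$ be a smooth radial function that equals $0$ for $|p|\le R$ and $1$ for $|p|\ge2R$. For each $t$, the function $h=\eta_\infty(m-1)$ is $O(p^{-1})$, and
$$h(p)=\frac1{2\pi i}\int_{\Gamma'}\frac{h_+(z)-h_-(z)}{z-p}dz+\mathcal T\big((m-1)\dbar\eta_\infty\big)(p).$$
By Step 1, the last term is at most $CN/(1+|p|)$. By \eqref{bc1} and \eqref{bc2}, the norms in $L^2(\Gamma')$ satisfy $\|h_+-h_-\|\le\epsilon(\|h_+\|+\|h_-\|)+C$. The boundary Cauchy operators are bounded on $L^2(\Gamma')$, so $\|h_\pm\|\le CN$ if $\epsilon$ is small enough. Hence
\begin{align}\label{mboundinfty}
|m-1|\le CN\Delta^{-1/2},\qquad|p|\ge2R.
\end{align}

\smallskip
{\it Step 3: The disk.} Let $\tilde m=\tilde\Phi e^{-\Theta}$. If $|p|\le\rho_2$ and $\re q<\re p$, then $E(q)<E(p)$ by \eqref{Ediff}. Lemma \ref{disklemma} therefore gives
\begin{align}\label{small}
\dbar\tilde m(p)=\sum_q\varepsilon_1(p,q)\tilde m(q),\qquad\tilde m(p)-m(p)=\sum_q\varepsilon_2(p,q)m(q),
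\end{align}
in the disk and in the annulus, respectively. The coefficients $\varepsilon_j$ are uniformly bounded and tend to $0$ almost everywhere as $t\to\infty$.

Let $\eta$ be smooth and radial, equal to $1$ for $|p|\le\rho_1$, and supported in $|p|<\rho_2$. Then $\eta\tilde m=\mathcal T(\tilde m\dbar\eta)+\mathcal T(\eta\dbar\tilde m)$. By \eqref{mbound} and \eqref{small}, the first term is $O(N)$ and the second is $o(1)\|\eta\tilde m\|_{L^\infty}$. Thus $|\eta\tilde m|\le CN$ for large $t$. Inverting the unitriangular relation between $\tilde m$ and $m$, we get $|m|\le CN$ for $\rho_0\le|p|\le\rho_1$. Together with Steps 1 and 2, this shows that \eqref{mbound} holds on all of $\Omega$. Finally, the identity $\int p^j\dbar(\eta\tilde m)\,dA=0$ and \eqref{small} imply
\begin{align}\label{moments}
\int p^jm\,\dbar\eta\,dA=o(N),\qquad j=0,1,2,\dots.
\end{align}

\smallskip
{\it Step 4: The limit.} By Montel's theorem, each sequence $t\to\infty$ has a subsequence along which $1/N\to c\in[0,1]$ and $m/N\to\mu$ locally uniformly in $\{|p|>\rho_0\}\setminus(\Gamma'\cup\sZ_0)$. By \eqref{mbound} and dominated convergence,
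\begin{align}\label{normalization}
c+\int_\Omega|\Pi\mu|\,dA=1.
\end{align}
We show that $B\mu/\delta$ extends to an entire function.

By \eqref{mbound} and \eqref{stokes}, the boundary values of $m/N$ on $\Gamma'$ converge to those of $\mu$ as distributions. Write $\mu_j(k)=\mu(l_j)$. In $D_1\cap\{\re k<k_0\}$, the factor $e^{-\theta_{21}}$ is bounded by $1$ and tends to $0$, by \eqref{Ediff}. Hence \eqref{stokes} shows that $e^{-\theta_{21}}m_1/N\to0$ as a distribution on $(\rho_0,k_0)$, and \eqref{bc1} gives $\mu_2=\overline{\mu_1}$ there. For $k>k_0$, we rewrite \eqref{bc1} as
$$\overline{m_2}+\omega\bar r_1e^{\theta_{21}}m_2=(1-|r_1|^2)m_1.$$
Now $e^{\theta_{21}}$ is the decaying factor, and we get $\overline{\mu_2}=(1-|r_1|^2)\mu_1$. This is the jump of $\delta$. In the same way, \eqref{bc2} gives $\mu_3=\overline{\mu_2}$ on $\arg k=\pi/3$. So the two distributional boundary values of $\mu/\delta$ agree on $\Gamma'$ away from the points $\omega^{\pm1}k_0$, and $\mu/\delta$ continues analytically across. Near these two points, \eqref{mbound} and the mean value property give $|\mu/\delta|\le C|p-\omega^{\pm1}k_0|^{-1/2}$, so the singularities are removable.

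On a small circle around $\zeta\in\sZ_0$, \eqref{hatPhi} gives $\hat m=(p-\zeta)^{d(\zeta)}m+o(N)$. By the maximum principle, $\hat m/N$ converges uniformly inside the circle. Its limit is an analytic extension of $(p-\zeta)^{d(\zeta)}\mu$, so $B\mu$ is regular at $\zeta$. By \eqref{moments}, the Laurent series of $\mu$ in $\rho_0<|p|<\rho_2$ contains no negative powers, so $\mu$ extends analytically to the disk.

Thus $B\mu/\delta$ is entire. By \eqref{mboundinfty} and the mean value property it is bounded, and it tends to $c$ as $p\to+\infty$. Hence $\mu=c\delta/B$, and \eqref{normalization} forces $c>0$. Since the sequence was arbitrary, $N(t)$ is bounded as $t\to\infty$, and $(a)$--$(c)$ follow.
\end{proof}

\section{Proof of Theorem \ref{globalth}}\label{blowsec}
\subsection{The heat equation}
We continue to assume that $T_+=\infty$. For real $\sigma_0\in C_c^\infty(\R)$, let $\sigma$ be the solution of
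$$\sigma_t=\sigma_{xx}+\tfrac43u\sigma,\qquad\sigma(\cdot,0)=\sigma_0,$$
given by Duhamel's formula. On bounded time intervals, $\sigma$ and its derivatives decay faster than any exponential in $x$. If $\sigma_0\ge0$, then $\sigma\ge0$. Define
$$\hat\sigma(\kappa)=\int_\R\sigma_0(y)g^\dagger(y,0,\kappa)\,dy,\qquad\kappa\in\bar\Sigma,$$
and note that $|\hat\sigma(\kappa)|\le Ce^{C|\kappa|}$.

\begin{lemma}[Integral representation]\label{heatlemma}
For $x\in\R$ and $t>0$, with the arc oriented counterclockwise,
$$\sigma(x,t)=\lim_{R\to\infty}\frac1{2\pi i}\int_{\Sigma\cap\{|\kappa|=R\}}\frac{f(x,t,\kappa)\hat\sigma(\kappa)}{a(\kappa)}\,d\kappa.$$
\end{lemma}
\begin{proof}
Let $k\in D_1$ be large, and put $\kappa=-l_1$ and $\lambda=k^3=-\kappa^3$. Let $\{\psi_j\}$ be the basis dual to \eqref{phidef}. Then $\psi_1=g^\dagger(\kappa)/(3\kappa^2a(\kappa))$. Each $\psi_j$ is the Wronskian of two of the $\varphi_i$ divided by a multiple of $k^3$, so \eqref{phiinfty} gives $|\psi_j|\le C|k|^{-2}|e^{-\Theta(l_j)}|$ uniformly in $x$. At time $t$, define
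\begin{align*}
\mathcal Rh(x)&=\varphi_1(x)\int_\R\psi_1h\,dy-\int_x^\infty K(x,y)h(y)\,dy\\
&=\varphi_1(x)\int_{-\infty}^x\psi_1h\,dy-\sum_{j=2}^3\varphi_j(x)\int_x^\infty\psi_jh\,dy.
\end{align*}
Integration by parts in the first line gives $\mathcal R(\sL-\lambda)\sigma=\sigma$.

We claim that $\mathcal Rh(x)=O(k^{-2})$ for $h=\sL\sigma$. Since $\re l_1<0<\re l_3$, this is clear from the second line when $\re l_2\ge0$. When $\re l_2<0$, write $\int_x^\infty=\int_\R-\int_{-\infty}^x$ in the term $j=2$. Only $\varphi_2\int_\R\psi_2h\,dy$ needs an estimate. Since $h_t=\sA h$, the integral is independent of time, and at time $0$ it is $O(e^{C|k|})$. In this range $\re(l_2^2)\le-|k|^2/2$, so $\varphi_2=O(e^{C|k|-t|k|^2/2})$. The claim follows.

Hence $\mathcal R\sigma=-\sigma/\lambda+O(k^{-5})$. Since $\int\psi_1\sigma\,dy$ is also independent of time, this says that
$$\frac{f(x,t,\kappa)\hat\sigma(\kappa)}{a(\kappa)}-3\kappa^2\int_x^\infty K(x,y)\sigma(y,t)\,dy=\frac{3\sigma(x,t)}\kappa+O(\kappa^{-3}).$$
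This holds in the lower half of $\Sigma$, and by conjugation in all of $\Sigma$. Now integrate over the arc. The term with $K$ contributes the integral of an entire function of $\lambda$ over a full circle, which is zero.
\end{proof}

\begin{proposition}[Limit of the heat flow]\label{heatprop}
For each admissible $k_0$ there is a constant $c(k_0)>0$ such that, for all $0\le\sigma_0\in C_c^\infty(\R)$,
\begin{align}\label{heatlimit}
\lim_{t\to\infty}\sqrt t\,e^{k_0^2t}\sigma(2k_0t,t)=c(k_0)\hat\sigma(k_0).
\end{align}
\end{proposition}
\begin{proof}
Choose $\alpha\in(\pi/4,\pi/3)$ such that the contour $\mathcal C=\{k_0+se^{\pm i\alpha}:s\ge0\}$, oriented upward, avoids $-\sZ_0$. In Lemma \ref{heatlemma}, the parts of the arc between $\mathcal C$ and $\partial\Sigma$ do not contribute in the limit, because $e^{\kappa^2t}$ has Gaussian decay there. By the residue theorem,
\begin{align}\label{contour}
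e^{k_0^2t}\sigma(2k_0t,t)=\frac1{2\pi i}\int_{\mathcal C}e^{t(\kappa-k_0)^2}m(-\kappa)\frac{\hat\sigma(\kappa)}{a(\kappa)}\,d\kappa+S(t),
\end{align}
where $S(t)$ is the sum of the residues at the finitely many zeros of $a$ to the right of $\mathcal C$. Substitute $\kappa=k_0+z/\sqrt t$. By Proposition \ref{limitprop} and dominated convergence, the first term on the right-hand side of \eqref{contour} is
$$t^{-1/2}\big(c(k_0)\hat\sigma(k_0)+o(1)\big),\qquad c(k_0)=\frac{\delta(-k_0)}{2\sqrt\pi\,B(-k_0)a(k_0)}>0.$$

It remains to show that $S(t)$ is exponentially small. Inverting \eqref{hatPhi}, we write $f(\kappa)=\Phi(-\kappa)$ near each of these zeros as a combination of the $\hat\Phi(-\omega^j\kappa)$ with meromorphic coefficients. After rotating the variable in each term, we obtain
$$S(t)=\sum_{\zeta\in\sZ_0}\res_{p=\zeta}\gamma(p)\hat m(p)e^{t(p+k_0)^2},$$
where $\gamma$ is meromorphic near $\sZ_0$ and independent of $t$. Let $\sZ_1$ be the set of $\zeta\in\sZ_0$ at which $\gamma$ has a pole, say of order $\nu_\zeta+1$. By Proposition \ref{limitprop}$(c)$,
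$$S(t)=\sum_{\zeta\in\sZ_1}t^{\nu_\zeta}e^{t(\zeta+k_0)^2}(C_\zeta+o(1)),\qquad C_\zeta\ne0.$$

Suppose that $E(\zeta)>0$ for some $\zeta\in\sZ_1$. Let $(E_1,\nu)$ be the lexicographically largest of the pairs $(E(\zeta),\nu_\zeta)$. Dividing \eqref{contour} by $t^\nu e^{tE_1}$, we find that a nonnegative function equals $\tau(t)+o(1)$, where
$$\tau(t)=\sum_{(E(\zeta),\nu_\zeta)=(E_1,\nu)}C_\zeta e^{it\im((\zeta+k_0)^2)}.$$
By \eqref{admissible}, the frequencies in this sum are distinct and nonzero. So $\tau$ has mean value zero, and since $|\tau|-\tau\to0$, so does $|\tau|$. But $\tau$ is bounded and $|\tau|^2$ has mean value $\sum|C_\zeta|^2>0$, a contradiction. As $E(\zeta)\ne0$ by \eqref{admissible}, we conclude that $E(\zeta)<0$ for all $\zeta\in\sZ_1$.
\end{proof}

\subsection{Global solutions are solitonless}

\begin{proposition}\label{blowprop}
If $T_+=\infty$, then the data are solitonless.
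\end{proposition}
\begin{proof}
By \eqref{heatlimit}, $g^\dagger(\cdot,0,k)\ge0$ for all admissible $k$, and by continuity for all $k\ge k_*$. Suppose that $k_*>0$. Then $a(k_*)b(k_*)=0$. The second symmetry in \eqref{symm} preserves $T_+$, so we may assume that $a(k_*)=0$. This contradicts Lemma \ref{realzerolemma}. Hence $k_*=0$ and $H(\cdot,0)\ge0$.

Next, let $\sigma^1_0,\sigma^2_0\ge0$, with the support of $\sigma^1_0$ to the left of that of $\sigma^2_0$. As in \cite{KM1959}, consider
$$D=\sigma^1(x_1,t)\sigma^2(x_2,t)-\sigma^2(x_1,t)\sigma^1(x_2,t),\qquad x_1\le x_2.$$
This function solves $D_t=D_{x_1x_1}+D_{x_2x_2}+\frac43(u(x_1,t)+u(x_2,t))D$. It vanishes for $x_1=x_2$ and at infinity, and it is nonnegative at $t=0$. By the maximum principle, $D\ge0$. Taking $x_j=2k_jt$ with admissible $k_1<k_2$ and using \eqref{heatlimit}, we get $\hat\sigma^1(k_1)\hat\sigma^2(k_2)\ge\hat\sigma^2(k_1)\hat\sigma^1(k_2)$. Letting $\sigma_0^j$ concentrate at $y_j$, we conclude by continuity that
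$$g^\dagger(y_1,0,k_1)g^\dagger(y_2,0,k_2)\ge g^\dagger(y_2,0,k_1)g^\dagger(y_1,0,k_2),\qquad y_1<y_2,\quad0\le k_1<k_2.$$
In particular, $W(H,g^\dagger(k))\ge0$ at $t=0$ for all $k>0$. Dividing by $k$ and letting $k\to0$ gives $W(H,H_1)\ge0$, where $H_1=\partial_\kappa g^\dagger|_{\kappa=0}$. Now $\sL^\dagger H_1=0$, and $H_1-x$ decays rapidly as $x\to-\infty$. So $W(H,H_1)$ solves $\sL\varphi=0$ and tends to $1$ at $-\infty$. It therefore equals $G$, and $G(\cdot,0)\ge0$.

The same argument applies with any $t\ge0$ as the initial time. So $G,H\ge0$ on $\R\times[0,\infty)$. Since $G_t=\sA G$ and $H_t=-\sA H$, the strong maximum principle shows that $(\mathrm P_1)$ holds. Lemma \ref{Ptosol} completes the proof.
\end{proof}

We can now finish the proof of Theorem \ref{globalth}. Lemmas \ref{disclemma}--\ref{soltoP} show that $(i)$, $(ii)$, and $(iii)$ are equivalent. By Proposition \ref{globalprop}, they imply $(iv)$, $(v)$, and the uniform bound. Proposition \ref{blowprop} shows that $(iv)$ implies $(i)$, and by the first symmetry in \eqref{symm} so does $(v)$. The last assertion follows from Lemma \ref{locallemma}. \qed

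\subsection{Proofs of the corollaries}\label{corsec}
If $T_+$ or $T_-$ is infinite, then \eqref{miura} holds and $\int u_0\,dx=-\frac12\int Q\,dx\le0$. Equality forces $w=z=0$. Then $u_0=0$ and $G(\cdot,0)=1$, and $\sL G=0$ gives $v_0=0$. This proves Corollary \ref{masscor}.

If $v_0=0$, let $y$ be the solution of $y''+\frac12u_0y=0$ that tends to $1$ at $-\infty$. A computation gives $\sL(y^2)=0$, so $G(\cdot,0)=H(\cdot,0)=y^2$. Thus $(iii)$ holds if and only if $y$ has no zeros. By Sturm's oscillation theorem, this is equivalent to $-\partial_x^2-\frac12u_0\ge0$. This proves Corollary \ref{restcor}. \qed

\appendix
\section{Uniqueness for RH problem \ref{RHn}}
In this appendix, $(x,t)$ is fixed, and $r_1:(0,\infty)\to\C$ and $r_2:(-\infty,0)\to\C$ are any continuous functions that satisfy $|r_j|<1$ and tend to $0$ at infinity. Nothing more is assumed at the origin.

Let $\mathcal N$ be the space of bounded row vectors satisfying (a) and (b) of RH problem \ref{RHn}. Since $V(k)=\mathcal AV(\omega k)\mathcal A^{-1}=\mathcal B\overline{V(\bar k)}^{-1}\mathcal B$, the maps
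$$(\mathsf Tn)(k)=n(\omega k)\mathcal A^{-1},\qquad(\mathsf Cn)(k)=\overline{n(\bar k)}\mathcal B$$
act on $\mathcal N$. We call $n$ {\it symmetric} if $\mathsf Cn=n$ and $\mathsf Tn=\omega^jn$ for some $j$.

\begin{lemma}[The product of the components]\label{productlemma}
If $n\in\mathcal N$ is symmetric, then the real part of $F=n_1n_2n_3$ does not change sign in $D_1$.
\end{lemma}
\begin{proof}
Consider the boundary values from the upper half-plane on $\R\setminus\{0\}$. The jump condition and $\mathsf Cn=n$ show that $n_3$ is real and that
\begin{align}\label{appbc}
n_2=\overline{n_1}+\varrho n_1,\qquad\varrho=\begin{cases}-r_1e^{-\theta_{21}},&k>0,\\ \bar r_2e^{-\theta_{21}},&k<0.\end{cases}
\end{align}
Hence
\begin{align}\label{disks}
|F-c|\le|\varrho||c|,\qquad c=n_3|n_1|^2\in\R.
\end{align}
Since $\mathsf Tn=\omega^jn$, we have $F(\omega k)=F(k)$. So an inequality of the form \eqref{disks} holds on both boundary rays of $D_1$. If $C>\sup|c|$, the boundary values of $F$ therefore lie in the union of two tangent disks,
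$$\mathcal K=\{|z-C|\le C\}\cup\{|z+C|\le C\}.$$
The complement of $\mathcal K$ is connected. So for each $z_0\notin\mathcal K$ there is a polynomial $P$ with $|P(z_0)|>\max_{\mathcal K}|P|$. The Phragm\'en-Lindel\"of principle for the bounded function $P\circ F$ shows that $F$ omits $z_0$. Thus $F(D_1)\subset\mathcal K$. The set $F(D_1)$ is either a point or open and connected, so it lies in one of the two disks.
\end{proof}

\begin{proposition}[Vanishing lemma]\label{vanishing}
If $n\in\mathcal N$ and $n=O(k^{-1})$ as $k\to\infty$, then $n=0$. In particular, RH problem \ref{RHn} has at most one solution.
\end{proposition}
\begin{proof}
We have $\mathsf T^3=\mathsf C^2=I$ and $\mathsf{CTC}=\mathsf T^{-1}$. Since $\mathsf C$ is antilinear, it preserves each eigenspace of $\mathsf T$. Hence $n$ is a linear combination of symmetric elements that are $O(k^{-1})$, and we may assume that $n$ is symmetric. By Lemma \ref{productlemma}, after replacing $n$ by $-n$ if necessary, we have $\re F\ge0$ in $D_1$.

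Regard $F$ as a function of $\lambda=k^3$ in the upper half-plane. It is bounded and $O(\lambda^{-1})$, so Cauchy's theorem shows that $\int_{-R}^RF\,d\lambda$ is bounded as $R\to\infty$. Thus $\re F\in L^1(\R)$. By \eqref{disks},
\begin{align}\label{FreF}
|F|\le\frac{1+|\varrho|}{1-|\varrho|}\re F\qquad\text{on }\R\setminus\{0\}.
\end{align}
Since $\varrho\to0$ at infinity and $F$ is bounded, it follows that $F\in L^1(\R)$. Letting $\epsilon\downarrow0$ in the identity $\int_\R F(\lambda)(1-i\epsilon\lambda)^{-1}d\lambda=0$, we obtain $\int_\R F\,d\lambda=0$. Hence $\re F=0$ on $\R\setminus\{0\}$, and \eqref{FreF} gives $F\equiv0$.

So one component of $n$ vanishes identically in $D_1$. By \eqref{appbc}, $n_1$ and $n_2$ have the same zeros on $\arg k=0$. By rotation, $n_2$ and $n_3$ have the same zeros on $\arg k=\pi/3$. An analytic function that vanishes on a boundary ray is zero, so all three components vanish in $D_1$. By symmetry, $n=0$.
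\end{proof}

\end{document}
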